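\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\usepackage[colorlinks,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{rem*}{Remark}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}

\title{Fast Convergence of Sinkhorn's Algorithm via Data Augmentation:\\ Smooth, Nonsmooth, and Multi-Marginal Costs}
\author{Claude}
\date{Autonomous unpublished manuscript}

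\begin{document}
\maketitle

\begin{abstract}
We determine the worst-case rate of linear convergence of Sinkhorn's algorithm for entropic optimal transport. Fix any cost, any regularization $\eps>0$, and any first marginal $\mu$. We prove that the number of cycles needed to halve the error, in the worst case over the second marginal and the initialization, equals up to universal constants the worst-case relaxation time of an associated data augmentation (DA) chain. Following an idea of Lee and Zhang, we bound this relaxation time using only the isoperimetry of $\mu$ and the regularity of one conditional law. Concretely, if $\mu$ has a density bounded above and below on a bounded connected Lipschitz domain and the cost is $|x-y|^p$ with $p>0$, then reducing the error by a factor $\delta$ takes $\Theta(\eps^{-\max\{1,2/p\}}\log(1/\delta))$ cycles in the worst case. For the quadratic cost, this replaces the $\eps^{-2}$ bound of Chizat, Delalande and Va\v{s}kevi\v{c}ius for non-log-concave densities by the optimal $\eps^{-1}$. We also obtain a dimension-free rate for Lipschitz costs under a Poincar\'e inequality, linear rates for large empirical measures, and an $\mathcal O(\eps^{-1}\log(1/\delta))$ bound for the multi-marginal algorithm, where the earlier linear rate was exponential in $1/\eps$.
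\end{abstract}

\section{Introduction}

Many problems in statistics and machine learning call for an optimal coupling of two probability measures $\mu$ on $\X$ and $\nu$ on $\Y$. The standard approach \cite{cuturi} fixes a cost $c$ and a regularization $\eps>0$, and minimizes
\begin{equation}\label{e:eot}
\int c\,d\pi+\eps\KL(\pi\|\mu\otimes\nu)
\end{equation}
over couplings $\pi$ of $\mu$ and $\nu$. Sinkhorn's algorithm \cite{sinkhorn} finds the minimizer $\pi^*$ by correcting the two marginals in turn. Writing $\pi^\X$ and $\pi^\Y$ for the marginals of $\pi$, one cycle is
\begin{equation}\label{e:cycle}
\pi_{t+1/2}=\frac{d\mu}{d\pi_t^\X}(x)\,\pi_t,\qquad \pi_{t+1}=\frac{d\nu}{d\pi_{t+1/2}^\Y}(y)\,\pi_{t+1/2}.
\end{equation}

The algorithm has no step size, and a cycle consists of two applications of the kernel $e^{-c/\eps}$. Its running time is therefore decided by the number of cycles. Problem \eqref{e:eot} approximates optimal transport only for small $\eps$, and this is where the algorithm slows down. The basic question is how the contraction factor of the error $D_t=\KL(\pi^*\|\pi_t)$ depends on $\eps$. Is its distance from one polynomially or exponentially small, and in the first case, with which exponent?

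This paper answers the question in the worst case over $\nu$. We reduce it to a question about a two-block Gibbs sampler, losing only a universal constant, and then solve that question for the standard costs.

\subsection{Past work on the convergence of Sinkhorn's algorithm}

The classical results use Hilbert's projective metric \cite{franklin,cgp}. For a cost of oscillation $c_\infty$, they give a contraction factor $1-e^{-\mathcal O(c_\infty/\eps)}$. Carlier \cite{carlier} proved a rate of the same type for several marginals. Unbounded costs are treated in \cite{cdg,eckstein}. Other works obtain constants polynomial in $1/\eps$, but with an error that decays only polynomially in $t$ \cite{awr,dgk,ghosal}. For smooth positive marginals on the torus, Berman \cite{berman} showed that $\mathcal O(\eps^{-1}\log\eps^{-1})$ cycles approximate the unregularized potential.

The closest work is that of Chizat, Delalande and Va\v{s}kevi\v{c}ius \cite{cdv}, which builds on a strong concavity estimate of Delalande \cite{delalande}. For a semiconcave cost and a density bounded above and below on a convex domain, they prove the contraction factor $1-\Omega(\eps^2)$. They improve it to $1-\Omega(\eps)$ in special cases, such as a log-concave $\mu$ with the cost $-\langle x,y\rangle$, and show by a Gaussian example that order $\eps$ cannot be beaten. This leaves a gap of a factor $\eps$ for general densities.

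Chiarini, Conforti, Greco and Tamanini \cite{ccgt} combine a Talagrand inequality for one marginal with semiconcavity of the potentials. They reach order $\eps$ for the quadratic cost under log-concavity assumptions, including on unbounded spaces, and order $\eps^2$ for Lipschitz costs with bounded Hessian. We do not know of earlier sharp rates for nonsmooth costs such as $|x-y|$, or of a linear rate polynomial in $\eps$ for the multi-marginal algorithm.

Near $\pi^*$, the rate is governed by the second singular value of $\pi^*$ \cite{knight}. Poincar\'e-type inequalities have been used to bound related Hessians in semi-discrete transport \cite{kmt}, in statistical estimation \cite{stromme}, and in the stability theory of transport maps on non-convex domains \cite{klm}. The difficulty addressed here is to turn such spectral information into a global rate without loss.

\subsection{A conductance-based method for controlling the convergence of Sinkhorn's algorithm}

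Lee and Zhang \cite{lz} bound the mixing time of a DA chain, which alternately draws $Y\mid X$ and $X\mid Y$, from two facts.\footnote{Formal definitions for this subsection are in Section~\ref{s:setup}, and $\Ch(\mu)$ is defined in Section~\ref{s:iso}.} The law of $X$ satisfies an isoperimetric inequality, and the laws of $Y\mid X=x$ overlap for nearby $x$. The second half of the update needs no analysis, because it cannot increase total variation distance.

This suits Sinkhorn's algorithm. After the first half of any cycle, the plan has the form
\begin{equation}\label{e:family}
\Pi_m(dx,dy)=\mu(dx)\,p^m_x(dy),\qquad p^m_x(dy)\propto e^{-c(x,y)/\eps}\,m(dy).
\end{equation}
We know almost nothing about the measure $m$, and hence about the law of $X\mid Y$. However, the law of $X$ is exactly $\mu$, and the overlap of the laws $p_x^m$ can be bounded from $c$ alone. The method of \cite{lz} therefore gives bounds that are uniform in $m$.

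Let $R=R(\mu,c,\eps)\in[1,\infty]$ be the supremum over $m$ of the relaxation time of the DA chain of $\Pi_m$. Our first result says that $R$ determines the global behavior of the nonlinear iteration \eqref{e:cycle}.

\begin{theorem}[Sinkhorn's algorithm and DA chains]\label{t:general}
For every measurable cost $c$, every $\mu$, every $\eps>0$, and every integer $t\ge1$,
\[
\Big(1-\frac1R\Big)^{2t}\le\sup_{\nu,\,\pi_0}\frac{D_t}{D_0}\le\Big(1-\frac1{8000R}\Big)^{t}.
\]
\end{theorem}

The lower bound is the classical linearization. The upper bound is the new part. It needs no burn-in and no bound on $c$, although it deduces a contraction of entropy from a spectral gap. Together with the conductance argument, it gives the following criterion.

\begin{cor}[Conductance-based bound for Sinkhorn's algorithm]\label{c:general}
Suppose the following.
\begin{enumerate}
\item (Isoperimetry) $\mu$ has a finite Cheeger constant $\Ch(\mu)$.
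\item (One-step overlap) $|c(x,y)-c(x',y)|\le\eps$ for all $y$ whenever $\dist(x,x')\le\Delta$.
\end{enumerate}
Then $R\le C\max\{1,\Ch(\mu)^2/\Delta^2\}$. Hence, for every $\nu$ and $\pi_0$, we have $D_t\le\delta D_0$ once $t\ge C\max\{1,\Ch(\mu)^2/\Delta^2\}\log(1/\delta)$.
\end{cor}

Some connectivity of $\mu$ is necessary. If $\mu$ is uniform on $\X=\Y=\{0,1\}$ and $c(x,y)=|x-y|$, the uniform measure $m$ gives $R\ge\cosh^2(1/(2\eps))$.

For smooth costs, the worst-case overlap scale $\Delta\asymp\eps$ is too pessimistic. We show that the Fisher information of $x\mapsto p_x^m$, which can be of order $\eps^{-2}$ at individual points, is only of order $\eps^{-1}$ on average. Combined with isoperimetry, this gives $R=\mathcal O(\eps^{-1})$.

\subsection{Our contributions}
\begin{enumerate}
\item We characterize the worst-case convergence time of Sinkhorn's algorithm up to universal constants (Theorem~\ref{t:general}).
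\item We prove the optimal order $\eps^{-1}$ for smooth costs without log-concavity of $\mu$ or convexity of its support. We also find the exact exponent for every power cost. Table~\ref{tab} lists the bounds.
\item We extend the upper bounds to empirical measures and to any number of marginals.
\end{enumerate}

\begin{table}[ht]
\centering\small
\caption{Cycles needed for $D_t\le\delta D_0$, divided by $\log(1/\delta)$. A \emph{regular} measure has a density bounded above and below on a bounded connected Lipschitz domain. Except in the first row, only the dependence on $\eps$ and $N$ is shown.}\label{tab}
\begin{tabular}{llll}
\toprule
Cost & First marginal & Cycles & Result\\
\midrule
$L$-Lipschitz in $x$ & Poincar\'e constant $C_P$ & $\mathcal O(1+C_PL^2/\eps^2)$ & Theorem~\ref{t:bounds}(1)\\
$C^2$ in $x$ & regular & $\mathcal O(\eps^{-1})$ & Theorem~\ref{t:bounds}(2)\\
bounded, semiconcave in $x$ & regular, convex domain & $\mathcal O(\eps^{-1})$ & Theorem~\ref{t:bounds}(3)\\
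$|x-y|^p$, $p>0$ & regular & $\Theta(\eps^{-\max\{1,2/p\}})$ & Theorem~\ref{t:power}\\
$|x-y|^p$, $p>0$ & large sample from a regular law & $\mathcal O(\eps^{-\max\{1,2/p\}})$ & Corollary~\ref{c:sample}\\
bounded $C^2$, $N$ marginals & first $N-1$ regular & $\mathcal O(N^3\eps^{-1})$ & Theorem~\ref{t:multi}\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Notations}
The letter $C$ denotes a universal constant that may change between occurrences. All spaces are Polish and all functions are Borel measurable.

\paragraph*{Functions} We write $\osc h=\sup h-\inf h$ and $c_\infty=\osc c$. On a metric space, $|\nabla h|(x)=\limsup_{x'\to x}|h(x')-h(x)|/\dist(x,x')$.

\paragraph*{Probabilistic distance} $\TV$ is total variation distance and $\KL$ is relative entropy. For densities $\alpha,\beta$ with respect to a common measure, the Hellinger distance $H(\alpha,\beta)=\|\sqrt\alpha-\sqrt\beta\|_2$ satisfies $H^2\le\KL$. The Donsker--Varadhan inequality states that $\KL(\alpha\|\beta)\ge\int h\,d\alpha-\log\int e^h\,d\beta$ for bounded $h$.

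\medskip
Section~\ref{s:setup} defines the algorithm and the DA chains. Section~\ref{s:main} states the results for specific costs, Section~\ref{s:proofs} contains the proofs, and Section~\ref{s:end} discusses what remains open.

\section{Problem setup}\label{s:setup}

\subsection{Sinkhorn's algorithm}

\paragraph*{Model} Let $\mu_1,\dots,\mu_N$ be probability measures, and let $c$ be a real function on the product of their spaces. A \emph{Gibbs plan} is a probability measure of the form
\[
\exp\Big(\sum_{j=1}^N\varphi_j(x_j)-\frac{c(x_1,\dots,x_N)}{\eps}\Big)\,\mu_1\otimes\dots\otimes\mu_N
\]
with real-valued \emph{potentials} $\varphi_j$. Except in Theorem~\ref{t:multi}, we take $N=2$ and $(\mu_1,\mu_2)=(\mu,\nu)$.

\paragraph*{Solution} We assume that some Gibbs plan $\pi^*$ has marginals $\mu_1,\dots,\mu_N$. For $N=2$, this holds if $c\ge0$ is $\mu\otimes\nu$-integrable, and $\pi^*$ is then the minimizer of \eqref{e:eot} \cite{nutz}. For bounded $c$ and any $N$, it holds with bounded potentials $\varphi_j^*$ \cite{cl}.

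\paragraph*{The algorithm} Update $j$ of Algorithm~\ref{a:sink} replaces the $j$-th marginal of the plan by $\mu_j$ and keeps the conditional law given $x_j$. For $N=2$ this is \eqref{e:cycle}. If an update sends $\pi$ to $\pi'$, and $\pi^{[j]}$ is the $j$-th marginal of $\pi$, the chain rule gives
\begin{equation}\label{e:chain}
\KL(\pi^*\|\pi)=\KL(\pi^*\|\pi')+\KL(\mu_j\|\pi^{[j]}),\qquad \KL(\mu_j\|\pi^{[j]})=\KL(\pi'\|\pi).
\end{equation}

\begin{algorithm}[ht]
\caption{Sinkhorn's algorithm}\label{a:sink}
\begin{algorithmic}[1]
\State \textbf{Input:} a Gibbs plan $\pi_0$ with potentials $\varphi_1,\dots,\varphi_N$.
\For{$t=1,2,\dots$}
\For{$j=1,\dots,N$}
\State $\varphi_j(x_j)\gets-\log\int\exp\big(\sum_{k\ne j}\varphi_k(x_k)-c/\eps\big)\prod_{k\ne j}\mu_k(dx_k)$.
\EndFor
\State Let $\pi_t$ be the Gibbs plan with the current potentials.
\EndFor
\end{algorithmic}
\end{algorithm}

\subsection{Convergence time}
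We measure the error by $D_t=\KL(\pi^*\|\pi_t)$. For bounded costs and potentials, $\eps D_t$ is the dual suboptimality studied in \cite{carlier,cdv}, and the usual start $\pi_0\propto e^{-c/\eps}\mu\otimes\nu$ has $\eps D_0\le c_\infty$.

The supremum in Theorem~\ref{t:general} runs over all $\nu$ for which $\pi^*$ exists and all Gibbs plans $\pi_0$ with $0<D_0<\infty$. The \emph{convergence time} $t_{\rm Sink}(\delta)$ is the least $t$ for which this supremum is at most $\delta\in(0,1)$. Theorem~\ref{t:general} implies
\begin{equation}\label{e:time}
\frac{R-1}{2}\log\frac1\delta\le t_{\rm Sink}(\delta)\le\Big\lceil8000R\log\frac1\delta\Big\rceil.
\end{equation}

\subsection{The associated DA chains}
A $\sigma$-finite measure $m$ on $\Y$ is \emph{admissible} if $Z_m(x)=\int e^{-c(x,y)/\eps}m(dy)\in(0,\infty)$ for $\mu$-almost every $x$. Then \eqref{e:family} defines a joint law $\Pi_m$. A Gibbs plan with first marginal $\mu$ equals $\Pi_m$ for $m=e^{\varphi_2}\nu$. Conversely, $\Pi_m$ is a Gibbs plan for its own marginals.

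Let $(X,Y)\sim\Pi_m$. The DA chain moves from $x$ by drawing $y\sim p_x^m$ and then drawing from the law of $X$ given $Y=y$. It is reversible with respect to $\mu$. Its spectral gap is $1-\rho_m^2$, where $\rho_m$ is the maximal correlation of $X$ and $Y$ \cite{lwk}. Thus its relaxation time $R_m=(1-\rho_m^2)^{-1}$ is the least constant, at least one, in either of the inequalities
\begin{equation}\label{e:R}
\Var w(Y)\le R_m\,\E\Var(w(Y)\mid X),\qquad \Var u(X)\le R_m\,\E\Var(u(X)\mid Y),
\end{equation}
for bounded $w$ and $u$. We set $R=\sup_mR_m$, over admissible $m$.

\section{Main results}\label{s:main}

By \eqref{e:time}, every bound on $R$ is a bound on the convergence time. We call $\mu$ \emph{$(\Omega,\kappa)$-regular} if $\Omega\subset\mathbb R^d$ is a bounded connected open set with Lipschitz boundary, and $\mu$ has a Lebesgue density on $\Omega$ with values in $[a,\kappa a]$ for some $a>0$. The constants $C_P$, $\Ch(\Omega)$ and $\Tr(\Omega)$ below are defined in Section~\ref{s:iso}.

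\paragraph*{Convergence for Lipschitz and smooth costs}

\begin{theorem}\label{t:bounds}
Let $\Y$ be arbitrary.
\begin{enumerate}
\item (Lipschitz costs) Let $\X$ be a metric space, let $\mu$ have Poincar\'e constant $C_P$, and let every $c(\cdot,y)$ be $L$-Lipschitz. Then $R\le1+4C_PL^2/\eps^2$.
\item (Smooth costs) Let $\mu$ be $(\Omega,\kappa)$-regular. Let $c(\cdot,y)$ be $C^2$ on a neighborhood of $\overline\Omega$, with first and second derivatives bounded uniformly in $y$. If $|\nabla_xc|\le L$ and $\tr\nabla_x^2c\le\xi$ there, with $\xi\ge0$, then
\[
R\le\kappa\Big(1+\frac{4\Ch(\Omega)\,[L(1+\Tr(\Omega))+\xi\Ch(\Omega)]}{\eps}\Big).
\]
\item (Semiconcave costs) Let $\X\subset\mathbb R^d$ be convex with diameter $\ell<\infty$. Let $\mu$ have a density with values in $[a,\kappa a]$ with respect to a log-concave probability measure on $\X$. If $c$ is bounded and $\frac\xi2|x|^2-c(x,y)$ is convex in $x$, with $\xi\ge0$, then
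\[
R\le e\kappa\Big(1+\frac{c_\infty+\xi\ell^2/2}{\eps}\Big).
\]
\end{enumerate}
\end{theorem}

See Section~\ref{s:bounds} for the proof. Part 1 allows unbounded spaces and costs. It needs no second derivatives, and the Poincar\'e inequality is weaker than the Talagrand inequality used in \cite{ccgt}. Part 2 allows non-convex supports. The estimate on $R$ in Part 3 is essentially that of \cite{delalande,cdv}. What is new there is its consequence through Theorem~\ref{t:general}: a global contraction factor $1-\Omega(\eps)$, with a dimension-free constant, in place of $1-\Omega(\eps^2)$.

\paragraph*{Convergence for power costs} Here the upper and lower bounds match for every regular $\mu$.

\begin{theorem}\label{t:power}
Let $\mu$ be $(\Omega,\kappa)$-regular, let $\Y$ be a closed ball containing all points within distance $2$ of $\Omega$, and let $c(x,y)=|x-y|^p$ with $p>0$. There are $C_1,C_2>0$, depending only on $\Omega,\kappa,\Y,p$, such that
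\[
C_1\eps^{-\max\{1,2/p\}}\le R\le C_2\eps^{-\max\{1,2/p\}}\qquad(0<\eps\le1).
\]
Hence $t_{\rm Sink}(\delta)=\Theta\big(\eps^{-\max\{1,2/p\}}\log(1/\delta)\big)$ for all small $\eps$ and all $\delta\le1/2$.
\end{theorem}

In practice the marginals are usually samples. The upper bound persists once the sample is large enough.

\begin{cor}\label{c:sample}
In the setting of Theorem~\ref{t:power}, let $\hat\mu$ be the empirical measure of $n$ independent draws from $\mu$, and put $h=\eps^{\max\{1,1/p\}}$. There is $C_3$, depending only on $\Omega,\kappa,\Y,p$, with the following property. If $\beta\in(0,1)$ and $n\ge C_3h^{-d}\log(2/(h\beta))$, then with probability at least $1-\beta$,
\[
R(\hat\mu,c,\eps)\le C_3\eps^{-\max\{1,2/p\}}.
\]
\end{cor}

On this event the convergence bound holds for all $\nu$ on $\Y$ at once, discrete or not. Both results are proved in Section~\ref{s:power}.

\paragraph*{Convergence with several marginals} For $j<N$, let $R^{(j)}$ be the constant $R$ obtained with $x=x_j$, $\mu=\mu_j$, and $y=(x_k)_{k\ne j}$.

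\begin{theorem}\label{t:multi}
Let $N\ge2$, let $c$ and the initial potentials be bounded, and put $\bar R=\max_{j<N}R^{(j)}$. Then for all $t\ge0$,
\[
D_{t+1}\le\Big(1-\frac1{C(N^3\bar R+N^2c_\infty/\eps)}\Big)D_t.
\]
\end{theorem}

See Section~\ref{s:multi} for the proof. Theorem~\ref{t:bounds} applies to each $R^{(j)}$. For example, the Wasserstein barycenter cost with regular marginals needs $\mathcal O(\eps^{-1}\log(1/\delta))$ cycles for fixed $N$. The exponent of $\eps$ cannot be improved over the class of smooth costs, which contains $|x_1-x_2|^2$.

\section{Proofs}\label{s:proofs}

\subsection{Proof strategy overview and preliminaries}
The proofs have two independent parts. We bound $R$ from isoperimetry and the regularity of $x\mapsto p_x^m$, and we convert $R$ into an entropy inequality. This subsection collects the tools for both.

\subsubsection{Isoperimetry}\label{s:iso}
The Cheeger constant $\Ch(\mu)$ and the Poincar\'e constant $C_P$ are the least constants in
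\[
\int|h|\,d\mu\le\Ch(\mu)\int|\nabla h|\,d\mu,\qquad\Var_\mu h\le C_P\int|\nabla h|^2\,d\mu,
\]
for bounded Lipschitz $h$ with median zero. Consider a partition $\X=S_1\sqcup S_2\sqcup S_3$ with $r=\dist(S_1,S_2)>0$. Apply the first inequality to $\min\{1,(\dist(\cdot,S_1)-\eta)_+/(r-2\eta)\}$ minus its median, and let $\eta\downarrow0$. This gives
\begin{equation}\label{e:three}
\mu(S_3)\ge\frac{\dist(S_1,S_2)}{\Ch(\mu)}\min\{\mu(S_1),\mu(S_2)\}.
\end{equation}

For a bounded connected Lipschitz domain $\Omega$, let $\Ch(\Omega)$ be the Cheeger constant of the uniform law. Let $\Tr(\Omega)$ be the least constant in $\int_{\partial\Omega}|h|\le\Tr(\Omega)\int_\Omega|\nabla h|$, for Lipschitz $h$ with median zero under that law. Both are finite, by the Poincar\'e inequality and the trace theorem in $W^{1,1}(\Omega)$ \cite{eg}.

\subsubsection{Conductance and relaxation time}
The next lemma is the method of \cite{lz}, stated for the relaxation time.

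\begin{lemma}[{\cite[Corollary 1.2 and Lemma 4.4]{lz}}]\label{l:cond}
Suppose that $\TV(p_x^m,p^m_{x'})\le1-\alpha$ for all $x,x'$ in a set of full $\mu$-measure with $\dist(x,x')\le\Delta$. Then $R_m\le512\,\alpha^{-2}\max\{1,\Ch(\mu)^2/\Delta^2\}$.
\end{lemma}

Appendix~\ref{a:aux} gives the short proof. We also need a bounded perturbation principle of Holley--Stroock type.

\begin{lemma}\label{l:compare}
Let $(\mu,c)$ and $(\mu',c')$ share the same $\Y$ and $\eps$. Suppose that $X\sim\mu$ is coupled with a variable $X'$ whose law has a density in $[a,\kappa a]$ with respect to $\mu'$. Suppose also that almost surely $|c(X,y)-c'(X',y)|\le\theta\eps$ for all $y$. Then $R_m(\mu,c)\le\kappa e^{4\theta}R_m(\mu',c')$ for every admissible $m$.
\end{lemma}

\begin{proof}
The two problems have the same admissible measures. Almost surely, the ratio of their kernels at $X$ and $X'$ lies in $[e^{-2\theta},e^{2\theta}]$. The quantity $\min_b\int(w-b)^2\,d\gamma$ is increasing and homogeneous in the measure $\gamma$. Hence $\Var w(Y)$ in the first problem is at most $\kappa ae^{2\theta}$ times its value in the second, and $\E\Var(w(Y)\mid X)$ is at least $ae^{-2\theta}$ times its value in the second. Apply \eqref{e:R}.
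\end{proof}

\subsubsection{From relaxation time to entropy}
The main technical step is the following lemma. It depends on the fact that the family \eqref{e:family} is closed under all bounded changes of $m$.

\begin{lemma}\label{l:key}
Suppose that $R<\infty$. Let $m$ be admissible and let $v:\Y\to\mathbb R$ be bounded. For $s\in[0,1]$, let $\pi^s=\Pi_{e^{sv}m}$, with second marginal $\nu^s$. Put
\[
f(x)=\log\int e^v\,dp_x^m,\qquad D=\KL(\pi^1\|\pi^0)=\int v\,d\nu^1-\int f\,d\mu.
\]
Then $\Var_\mu f\le4000RD$, and
\begin{equation}\label{e:mgf}
\log\int e^{\lambda v}\,d\nu^0\le\lambda\int f\,d\mu+2000\lambda^2RD\qquad\Big(0\le\lambda\le\frac1{4R}\Big).
\end{equation}
\end{lemma}

We will use one elementary fact repeatedly. By Chebyshev's covariance inequality, reweighting a probability measure by a nondecreasing function of $v$ makes the law of $v$ stochastically larger. We refer to this as \emph{monotonicity}.

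\subsection{Proof of Lemma~\ref{l:key}}
We join $m$ to a multiple of $e^vm$ by two different paths. The first produces a random variable $W$ with exponential tails at scale $R$. The second bounds a truncated variance of $W$ by $CRD$. The last step, which combines a tail bound with a variance bound, is in the spirit of Bobkov and Ledoux \cite{bl}. Write $p_x=p_x^m$, and let $V_s$ have the law of $v$ under $\nu^s$.

\paragraph*{Tilting one level at a time} For $\tau\in\mathbb R$, let $u_\tau(x)$ be the probability of $\{v>\tau\}$ under the kernel of the admissible measure $e^{(v-\tau)_+}m$. Explicitly,
\[
u_\tau(x)=\frac{A_\tau}{A_\tau+B_\tau},\qquad A_\tau=\int_{\{v>\tau\}}e^{v-\tau}\,dp_x,\qquad B_\tau=p_x(v\le\tau).
\]
As a function of $\tau$, this is right-continuous and nonincreasing. It equals $1$ for $\tau<\inf v$ and $0$ for $\tau\ge\sup v$. We can therefore define a pair $(X,W)$ by $X\sim\mu$ and $\mathbb P(W>\tau\mid X=x)=u_\tau(x)$.

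The Lipschitz function $\tau\mapsto\log\int e^{(v-\tau)_+}dp_x$ has derivative $-u_\tau(x)$ almost everywhere. It equals $f(x)-\tau$ for $\tau\le\inf v$, and it vanishes for $\tau\ge\sup v$. Integrating, we get $f(x)=b+\int_b^\infty u_\tau(x)\,d\tau$ for $b\le\inf v$. Thus
\begin{equation}\label{e:W}
\E[W\mid X]=f(X),\qquad D=\E V_1-\E W.
\end{equation}
Both $(v-\tau)_+$ and $v-(v-\tau)_+$ are nondecreasing functions of $v$. Monotonicity, applied for each $x$ and $\tau$, gives the stochastic orderings
\begin{equation}\label{e:order}
V_0\preceq W\preceq V_1,\qquad V_s\preceq V_1\quad(0\le s\le1).
\end{equation}

\paragraph*{Exponential tails} For $t>0$ we have $A_{\tau+t}\le e^{-t}A_\tau$ and $B_{\tau+t}\ge B_\tau$. Hence
\[
u_\tau-u_{\tau+t}\ge u_\tau-\frac{e^{-t}u_\tau}{e^{-t}u_\tau+1-u_\tau}\ge(1-e^{-t})\,u_\tau(1-u_\tau).
\]
Let $G(\tau)=\mathbb P(W>\tau)=\int u_\tau\,d\mu$. Inequality \eqref{e:R}, for the measure $e^{(v-\tau)_+}m$ and $w=\mathbf 1\{v>\tau\}$, reads
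\[
G(\tau)(1-G(\tau))\le R\int u_\tau(1-u_\tau)\,d\mu.
\]
The last two displays show that $G'\le-G(1-G)/R$ wherever $G$ is differentiable.

Let $M=\inf\{\tau:G(\tau)\le1/2\}$, which is a median of $W$. Almost everywhere, $G'\le-G/(2R)$ to the right of $M$, and $(1-G)'\ge(1-G)/(2R)$ to the left. A monotone function changes by at least the integral of the absolute value of its derivative. Apply this to $\log G$ and $\log(1-G)$, where they are finite. The function $T(r)=G(M+r)+1-G(M-r)$ then satisfies
\begin{equation}\label{e:tail}
T(r+t)\le e^{-t/(2R)}\,T(r)\qquad(r,t>0).
\end{equation}
Also, $T(r)=\mathbb P(|W-M|>r)$ for all but countably many $r>0$.

\paragraph*{Tilting all levels at once} Put $f_s(x)=\log\int e^{sv}dp_x$. Its first two derivatives in $s$ are the conditional mean and variance of $v$ given $X=x$ under $\pi^s$. Let $k(s)=\int\partial_s^2f_s\,d\mu$. Then
\[
\frac{d}{ds}\E V_s=k(s),\qquad D=\int(\partial_sf_s|_{s=1}-f_1)\,d\mu=\int_0^1s\,k(s)\,ds,\qquad\Var V_s\le R\,k(s),
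\]
where the last inequality is \eqref{e:R}. Since $\int_{1/2}^1s\,ds=3/8$, there is $s_0\in[1/2,1]$ with $k(s_0)\le8D/3$. For this $s_0$,
\[
\Var V_{s_0}\le\tfrac83RD,\qquad\E V_1-\E V_{s_0}=\int_{s_0}^1k(s)\,ds\le2D.
\]
Realize $W$, $V_{s_0}$ and $V_1$ as quantile functions of one uniform variable. By \eqref{e:W} and \eqref{e:order},
\[
\E|W-V_{s_0}|\le\E(V_1-W)+\E(V_1-V_{s_0})\le3D.
\]
The function $\chi(r)=\min\{r^2,R^2\}$ is $2R$-Lipschitz. With $b=\E V_{s_0}$, we obtain
\[
\E\chi(W-b)\le\Var V_{s_0}+6RD\le9RD.
\]
Let $W'$ be an independent copy of $W$. Since $M$ is a median, $|W-W'|\ge|W-M|$ with conditional probability at least $1/2$ given $W$. Moreover $\chi(r-r')\le2\chi(r)+2\chi(r')$. Therefore
\begin{equation}\label{e:trunc}
\E\chi(W-M)\le2\,\E\chi(W-W')\le8\,\E\chi(W-b)\le72RD.
\end{equation}

\paragraph*{Combining the two bounds} We have $\E\chi(W-M)=\int_0^R2rT(r)\,dr\ge R^2T(R)$. Split the following integral at $R$, and use \eqref{e:tail} and \eqref{e:trunc}:
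\begin{align*}
\Sigma:=\int_0^\infty re^{r/(4R)}T(r)\,dr
&\le\frac{e^{1/4}}2\,\E\chi(W-M)+e^{1/4}T(R)\int_0^\infty(R+t)e^{-t/(4R)}\,dt\\
&\le\frac{41}{2}e^{1/4}\,\E\chi(W-M)\le2000RD.
\end{align*}
By \eqref{e:W}, $\Var_\mu f\le\E(W-M)^2\le2\Sigma$, which is the first claim.

For the second claim, let $\psi(r)=e^r-1-r$ and $0\le\lambda\le1/(4R)$. Using $\log r\le r-1$, $\psi(r)\le\psi(|r|)$ and $e^r-1\le re^r$, we get
\[
\log\E e^{\lambda W}-\lambda\E W\le\E\psi(\lambda|W-M|)=\int_0^\infty\lambda(e^{\lambda r}-1)T(r)\,dr\le\lambda^2\Sigma.
\]
Since $V_0\preceq W$ and $\E W=\int f\,d\mu$, this proves \eqref{e:mgf}. \qed

\subsection{Proof of Theorem~\ref{t:general}}

\paragraph*{Upper bound} We may assume that $R<\infty$. We first show that any two Gibbs plans $\pi^0,\pi^1$ with first marginal $\mu$, and with second marginals $\nu^0,\nu^1$, satisfy
\begin{equation}\label{e:stable}
\KL(\pi^1\|\pi^0)\le8000R\,\KL(\nu^1\|\nu^0).
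\end{equation}
Write $\pi^0=\Pi_m$ and $\pi^1=\Pi_{e^vm}$, where $v$ is real-valued but possibly unbounded. Let $v_n=\max\{-n,\min\{v,n\}\}$ and $\pi^{(n)}=\Pi_{e^{v_n}m}$. Let $f^{(n)}$ and $D^{(n)}$ be the quantities of Lemma~\ref{l:key} for $v_n$. Both $v_n$ and $v-v_n$ are nondecreasing functions of $v$, so monotonicity gives
\[
\int v_n\,d\nu^1\ge\int v_n\,d\pi^{(n)}=\int f^{(n)}\,d\mu+D^{(n)}.
\]
Take $\lambda=1/(4000R)$. The Donsker--Varadhan inequality and \eqref{e:mgf} yield
\[
\KL(\nu^1\|\nu^0)\ge\lambda\int v_n\,d\nu^1-\log\int e^{\lambda v_n}d\nu^0\ge(\lambda-2000\lambda^2R)D^{(n)}=\frac{D^{(n)}}{8000R}.
\]
Since $e^{v_n}\le1+e^v$, dominated convergence shows that $\pi^{(n)}\to\pi^1$ in total variation. Lower semicontinuity of relative entropy now gives \eqref{e:stable}.

Apply \eqref{e:stable} with $\pi^1=\pi^*$ and $\pi^0=\pi_{t+1/2}$. By \eqref{e:chain}, used for both halves of the cycle,
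\[
D_{t+1}=\KL(\pi^*\|\pi_{t+1/2})-\KL(\nu\|\pi^\Y_{t+1/2})\le\Big(1-\frac1{8000R}\Big)D_t.
\]

\paragraph*{Lower bound} Fix an admissible $m$ with $\rho_m>0$. Let $\nu$ be the second marginal of $\Pi_m$, so that $\pi^*=\Pi_m$. Define $Qw(x)=\E[w(Y)\mid X=x]$ and $S=Q^*Q$. On mean-zero functions in $L^2(\nu)$, the top of the spectrum of $S$ is $\rho_m^2$. The value $1$ is not an eigenvalue there. Indeed, $Sw=w$ forces $w(Y)=Qw(X)$ almost surely, and $\pi^*$ is equivalent to a product measure.

Start from $\pi_0\propto e^{\tau w(y)}\pi^*$, with $w$ bounded. For $t\ge1$ we have $\pi_t=e^{a_t(x)+b_t(y)}\pi^*$, where
\[
b_0=\tau w,\qquad a_t=-\log Qe^{b_{t-1}},\qquad b_t=-\log Q^*e^{a_t}.
\]
Both $Q$ and $Q^*$ are Markov operators. So for fixed $t$ and $\tau\to0$, we have $a_t=-\tau QS^{t-1}w+\mathcal O(\tau^2)$ and $b_t=\tau S^tw+\mathcal O(\tau^2)$ in the supremum norm. It follows that
\[
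D_t=\int\psi(a_t+b_t)\,d\pi^*=\frac{\tau^2}2\langle w,S^{2t-1}(I-S)w\rangle+\mathcal O(\tau^3).
\]
Now regard $\pi_1$ as the initial plan. The supremum in the theorem is at least
\[
\frac{\langle w,S^{2t+1}(I-S)w\rangle}{\langle w,S(I-S)w\rangle}
\]
whenever the denominator is positive. By density, this remains true for all $w\in L^2(\nu)$. For $0<r<\rho_m^2$, choose $w\ne0$ in the spectral subspace of $(r,1)$. The ratio is then at least $r^{2t}$. Let $r\uparrow\rho_m^2$ and take the supremum over $m$. \qed

\subsection{Proofs of Corollary~\ref{c:general} and Theorem~\ref{t:bounds}}\label{s:bounds}

Fix an admissible $m$ and write $p_x=p_x^m$. The basic overlap estimate does not involve $m$:
\begin{equation}\label{e:overlap}
\sup_y|c(x,y)-c(x',y)|\le\theta\eps\quad\Longrightarrow\quad e^{-2\theta}\le\frac{dp_{x'}}{dp_x}\le e^{2\theta}.
\end{equation}
With $\theta=1$, it gives $\TV(p_x,p_{x'})\le1-e^{-2}$. Corollary~\ref{c:general} follows from Lemma~\ref{l:cond} and Theorem~\ref{t:general}.

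For Theorem~\ref{t:bounds}, fix a bounded $w$, and put $u(x)=\int w\,dp_x$ and $\sigma(x)^2=\Var_{p_x}w$. Since $\Var w(Y)=\Var_\mu u+\int\sigma^2d\mu$, it suffices to bound $\Var_\mu u$ by a multiple of $\int\sigma^2d\mu$.

\subsubsection{Lipschitz costs}
By \eqref{e:overlap},
\[
|u(x')-u(x)|=\Big|\int(w-u(x))\Big(\frac{dp_{x'}}{dp_x}-1\Big)dp_x\Big|\le\big(e^{2L\dist(x,x')/\eps}-1\big)\,\sigma(x).
\]
So $u$ is bounded and Lipschitz, with $|\nabla u|\le2L\sigma/\eps$. The Poincar\'e inequality gives Part 1.

\subsubsection{Smooth costs}
By Lemma~\ref{l:compare} with $\theta=0$, it suffices to treat the uniform law on $\Omega$. Integrals below are with respect to Lebesgue or surface measure.

\paragraph*{One-step overlap} Let $\zeta=\log Z_m$, and let $J(x)=\eps^{-2}\sum_i\Var_{p_x}(\partial_{x_i}c)$ be the trace of the Fisher information of $x\mapsto p_x$. The derivative bounds on $c$ justify differentiation under the integral, which gives
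\[
\nabla u=-\frac1\eps\Cov_{p_x}(w,\nabla_xc),\qquad\nabla\zeta=-\frac1\eps\int\nabla_xc\,dp_x,\qquad\operatorname{div}\nabla\zeta=J-\frac1\eps\int\tr\nabla_x^2c\,dp_x.
\]
Therefore
\begin{equation}\label{e:fisher}
|\nabla u|\le\sigma\sqrt J,\qquad|\nabla\zeta|\le L/\eps,\qquad J\le\operatorname{div}\nabla\zeta+\xi/\eps.
\end{equation}

\paragraph*{Isoperimetry} Subtract a constant from $w$ so that $u$ has median zero, and let $I=\int_\Omega|u||\nabla u|$. The function $u|u|$ also has median zero, so
\[
\int_\Omega u^2\le2\Ch(\Omega)I,\qquad\int_{\partial\Omega}u^2\le2\Tr(\Omega)I.
\]
By \eqref{e:fisher} and the divergence theorem,
\[
\int_\Omega u^2J\le\frac L\eps\Big(\int_{\partial\Omega}u^2+2I\Big)+\frac\xi\eps\int_\Omega u^2\le\frac{2K}\eps I,\qquad K:=L(1+\Tr(\Omega))+\xi\Ch(\Omega).
\]
The Cauchy--Schwarz inequality gives $I^2\le\int_\Omega u^2J\int_\Omega\sigma^2$, and hence $I\le(2K/\eps)\int_\Omega\sigma^2$. We conclude that $\int_\Omega u^2\le(4\Ch(\Omega)K/\eps)\int_\Omega\sigma^2$, which proves Part 2.

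\subsubsection{Semiconcave costs}
This argument follows \cite{delalande,cdv}. Let $\mu_0$ be the log-concave reference measure, fix $x_0\in\X$, and define
\[
F(x,s)=\eps\log\int e^{sw(y)-c(x,y)/\eps}\,m(dy)+\frac\xi2|x-x_0|^2.
\]
By H\"older's inequality, $F$ is jointly convex. Also $\osc F(\cdot,0)\le A:=c_\infty+\xi\ell^2/2$, and we may assume that $A>0$. Marginals of log-concave functions are log-concave \cite{prekopa}, so $s\mapsto\log\int e^{-F(x,s)/A}\mu_0(dx)$ is concave.

At $s=0$ we have $\partial_sF=\eps u$ and $\partial_s^2F=\eps\sigma^2$. With $\tilde\mu\propto e^{-F(\cdot,0)/A}\mu_0$, concavity at $s=0$ says that
\[
\Var_{\tilde\mu}u\le\frac A\eps\int\sigma^2\,d\tilde\mu.
\]
Thus $R_m(\tilde\mu,c)\le1+A/\eps$. The density $d\mu/d\tilde\mu$ varies by a factor of at most $e\kappa$, so Lemma~\ref{l:compare} gives Part 3. \qed

\subsection{Proofs of Theorem~\ref{t:power} and Corollary~\ref{c:sample}}\label{s:power}
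In this subsection, implicit constants depend only on $\Omega,\kappa,\Y,p$. Put $q=\min\{p,2\}$, so that $2/q=\max\{1,2/p\}$.

\paragraph*{Upper bound} For $p\le1$, we have $|c(x,y)-c(x',y)|\le|x-x'|^p$. Apply Corollary~\ref{c:general} to the uniform law with $\Delta=\eps^{1/p}$, and then Lemma~\ref{l:compare}. For $p\ge2$, apply Theorem~\ref{t:bounds}(2).

For $1<p<2$, let $c'(x,y)=(|x-y|^2+\eps^{2/p})^{p/2}$. Then $0\le c'-c\le\eps$. On bounded sets,
\[
|\nabla_xc'|=\mathcal O(1),\qquad\tr\nabla_x^2c'\le pd\,\eps^{1-2/p}.
\]
Theorem~\ref{t:bounds}(2) gives $R(\mu,c',\eps)=\mathcal O(\eps^{-2/p})$. Lemma~\ref{l:compare} with $\theta=1$ transfers this bound to $c$.

\paragraph*{Lower bound} If $p\le2$, take $z_0=0$, $U(z)=|z|^p$, and $m(dy)=\mathbf 1_\Y(y)\,dy$. If $p>2$, take $z_0=(1,0,\dots,0)$, $U(z)=|z|^p-1-p(z_1-1)$, and $m(dy)=e^{py_1/\eps}\mathbf 1_\Y(y)\,dy$. In both cases
\[
p_x^m(dy)\propto e^{-U(y-x)/\eps}\,\mathbf 1_\Y(y)\,dy.
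\]
Moreover, $a_1|z-z_0|^q\le U(z)\le a_2|z-z_0|^q$ for $z\in\Y-\Omega$, with constants $a_1,a_2>0$. For $p>2$, this holds because $U$ is strictly convex with a nondegenerate minimum $0$ at $z_0$. The ball $\Y$ contains the unit ball around $x+z_0$ for every $x\in\Omega$. Rescaling by $\eps^{1/q}$ gives
\[
\E|Y-X-z_0|^2\le\frac{\int_{\mathbb R^d}|z|^2e^{-a_1|z|^q/\eps}\,dz}{\int_{|z|\le1}e^{-a_2|z|^q/\eps}\,dz}=\mathcal O(\eps^{2/q}).
\]
Now use the second inequality in \eqref{e:R} with $u(x)=x_1$. We have $\E\Var(X_1\mid Y)\le\E|Y-X-z_0|^2$, while $\Var X_1$ is bounded below in terms of $\Omega$ and $\kappa$. Hence $R\ge C_1\eps^{-2/q}$. The statement about $t_{\rm Sink}$ follows from \eqref{e:time}.

\paragraph*{Empirical measures} Take a maximal $h$-separated subset of $\Omega$, and partition $\Omega$ into its Voronoi cells $\Omega_i$. Each cell has diameter at most $2h$, and contains the intersection of $\Omega$ with the open ball of radius $h/2$ around its center. Because the boundary is Lipschitz, $\mu(\Omega_i)\ge a_3h^d$ for a constant $a_3>0$. In particular, there are at most $(a_3h^d)^{-1}$ cells.

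By the Chernoff bound, $\hat\mu(\Omega_i)/\mu(\Omega_i)\in[1/2,3/2]$ for all $i$, except with probability at most $2(a_3h^d)^{-1}e^{-na_3h^d/12}$. This is at most $\beta$ when $C_3$ is large.

On this event, choose a cell $\Omega_i$ with probability $\hat\mu(\Omega_i)$. Then draw $X\sim\hat\mu(\cdot\mid\Omega_i)$ and $X'\sim\mu(\cdot\mid\Omega_i)$. The law of $X'$ has a density in $[1/2,3/2]$ with respect to $\mu$. Since $|X-X'|\le2h$, we have $|c(X,y)-c(X',y)|=\mathcal O(\eps)$ uniformly in $y\in\Y$. Lemma~\ref{l:compare} completes the proof. \qed

\subsection{Proof of Theorem~\ref{t:multi}}\label{s:multi}
Assume that $\bar R<\infty$, and consider cycle $t+1$. Let $\gamma_0=\pi_t$, and let $\gamma_j$ be the plan after update $j$, so that $\gamma_N=\pi_{t+1}$. Let $\varphi_j$ be the potential produced by update $j$, and put $g_j=\varphi_j^*-\varphi_j$. Both $\varphi_j$ and $\varphi_j^*$ have the form given in Algorithm~\ref{a:sink}, so each has oscillation at most $c_\infty/\eps$. Hence $\osc g_j\le b:=2c_\infty/\eps$.

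\paragraph*{Size of the potentials} For $j<N$, both $\gamma_j$ and $\pi^*$ have $j$-th marginal $\mu_j$. Also $d\pi^*/d\gamma_j=e^{g_j(x_j)+v}$, where $v$ is a bounded function of the other coordinates. Thus $g_j=-f$ in the notation of Lemma~\ref{l:key}. That lemma and \eqref{e:chain} give
\begin{equation}\label{e:varg}
\Var_{\mu_j}g_j\le4000\bar R\,\KL(\pi^*\|\gamma_j)\le4000\bar R\,D_t.
\end{equation}

\paragraph*{Size of the steps} Put $\Gamma=D_t-D_{t+1}$. By \eqref{e:chain}, $\Gamma=\sum_j\KL(\gamma_j\|\gamma_{j-1})$. The triangle inequality and the Cauchy--Schwarz inequality give $H(\gamma_j,\gamma_N)^2\le N\Gamma$ for every $j$.

\paragraph*{Conclusion} Let $\bar g_j=g_j-\int g_j\,d\mu_j$, so that $|\bar g_j|\le b$. We have $\log(d\pi^*/d\gamma_N)=\sum_jg_j$. The plans $\pi^*$ and $\gamma_j$ share their $j$-th marginal, so
\[
D_{t+1}\le\KL(\pi^*\|\gamma_N)+\KL(\gamma_N\|\pi^*)=\sum_{j<N}\int\bar g_j\,d(\gamma_j-\gamma_N).
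\]
In terms of densities,
\[
\gamma_j-\gamma_N=2\sqrt{\gamma_j}\,(\sqrt{\gamma_j}-\sqrt{\gamma_N})-(\sqrt{\gamma_j}-\sqrt{\gamma_N})^2.
\]
Each term of the sum is therefore at most $2(\Var_{\mu_j}g_j)^{1/2}H(\gamma_j,\gamma_N)+bH(\gamma_j,\gamma_N)^2$. With \eqref{e:varg}, we obtain
\[
D_t-\Gamma\le2\sqrt{4000\bar RN^3D_t\Gamma}+bN^2\Gamma\le\frac{D_t}2+(8000\bar RN^3+bN^2)\Gamma.
\]
Hence $D_t\le C(N^3\bar R+N^2c_\infty/\eps)\,\Gamma$, as claimed. \qed

\section{Conclusion and discussion}\label{s:end}

In the worst case over the second marginal, Sinkhorn's algorithm converges as fast as the associated DA chains relax. These chains can be analyzed from one marginal and one conditional law, and this gives the exact exponent of $\eps$ for every power cost. The following questions are not settled here.

\paragraph*{A fixed second marginal} Our lower bounds allow $\nu$ and $\pi_0$ to depend on $\eps$, and a particular $\nu$ may be easier. Moreover, $R$ can be infinite, as it is for a Gaussian $\mu$ with the quadratic cost and $\Y=\mathbb R^d$. In such cases one needs assumptions on both marginals, as in \cite{ccgt}.

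\paragraph*{Small samples} Corollary~\ref{c:sample} needs about $\eps^{-d}$ points when $p\ge1$. It would be useful to know whether fewer points suffice when both marginals are regular.

\paragraph*{Several marginals} We do not know whether the term $c_\infty/\eps$ can be removed from Theorem~\ref{t:multi} for $N\ge3$, or what the correct power of $N$ is. We have also made no attempt to optimize the constant $8000$.

\appendix
\section{Auxiliary proof}\label{a:aux}

The following argument is the standard conductance bound \cite{lovasz}, combined with the data processing step of \cite{lz}. We repeat it because our state space is a general metric space.

\begin{proof}[Proof of Lemma~\ref{l:cond}]
Let $P$ be the kernel of the DA chain, and let $\X_0$ be the given set of full measure. The law $P(x,\cdot)$ is obtained from $p_x^m$ by applying a Markov kernel that does not depend on $x$. Hence $\TV(P(x,\cdot),P(x',\cdot))\le1-\alpha$ for $x,x'\in\X_0$ with $\dist(x,x')\le\Delta$.

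For a measurable set $A$, define
\[
S_1=\{x\in\X_0\cap A:P(x,A^c)<\alpha/2\},\qquad S_2=\{x\in\X_0\setminus A:P(x,A)<\alpha/2\},
\]
and let $S_3$ be the rest of $\X$. If $x\in S_1$ and $x'\in S_2$, then $P(x,A)-P(x',A)>1-\alpha$. So $\dist(S_1,S_2)\ge\Delta$. By reversibility,
\[
\int_AP(x,A^c)\,\mu(dx)=\frac12\Big(\int_AP(x,A^c)\,\mu(dx)+\int_{A^c}P(x,A)\,\mu(dx)\Big)\ge\frac\alpha4\,\mu(S_3).
\]

If $\mu(S_1)\le\mu(A)/2$ or $\mu(S_2)\le\mu(A^c)/2$, then $\mu(S_3)\ge\frac12\min\{\mu(A),\mu(A^c)\}$. Otherwise \eqref{e:three} gives $\mu(S_3)\ge\frac{\Delta}{2\Ch(\mu)}\min\{\mu(A),\mu(A^c)\}$. Therefore the conductance satisfies
\[
\Phi:=\inf_{0<\mu(A)<1}\frac{\int_AP(x,A^c)\,\mu(dx)}{\min\{\mu(A),\mu(A^c)\}}\ge\frac\alpha8\min\Big\{1,\frac\Delta{\Ch(\mu)}\Big\}.
\]
The spectral gap of a reversible chain is at least $\Phi^2/8$ \cite{ls}, and the lemma follows.
\end{proof}

\end{document}
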